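\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{How far apart can very smooth numbers be?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for large $y\le\log x$, the interval from $x$ to $x+x\exp(-y^{1/2-o(1)})$ contains an integer with no prime factor greater than $y$. The result is unconditional, and the exponent $1/2$ is the one that the classical method reaches under the Riemann hypothesis. We also show that consecutive divisors of $n!$, away from the two ends, have ratio at most $1+\exp(-n^{2/5-o(1)})$. This improves the bound $1+\exp(-c(\log n)^2)$ of Berend and Harmse.
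\end{abstract}

\maketitle

\section{Introduction}

A positive integer is \emph{$y$-smooth} if none of its prime factors exceeds $y$. A long-standing problem of multiplicative number theory asks how short an interval starting at $x$ can be and still be certain to contain a $y$-smooth number (see, e.g., \cite{Granville,HT93}). For real $x\ge 1$ and $y\ge2$, we write $g(x,y)$ for the least $\delta\ge0$ such that $[x,x+\delta x]$ contains a $y$-smooth number.

When $y$ is fixed, the problem belongs to Diophantine approximation. Tijdeman \cite{Tijdeman} used linear forms in logarithms to show that $g(x,3)$ is bounded by a small negative power of $\log x$.

When $y$ is large, it is studied with Dirichlet polynomials. Balog \cite{Balog} found $x^\eps$-smooth numbers in all intervals $[x,x+x^{1/2+\eps}]$ with $x$ large. Matom\"aki and Radziwi\l\l{} \cite{MR} reduced the length to $O_\eps(\sqrt x)$, and Harman \cite{Harman} showed that Balog's theorem persists for $y\ge\exp((\log x)^{2/3+\eps})$. The exponent $2/3$ comes from the Vinogradov--Korobov zero-free region for the zeta function. Assuming the Riemann hypothesis, Younis \cite{Younis} allows $y$ to be a large power of $\log x$.

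Between these two regimes lie the very smooth numbers, for which $y=(\log x)^\kappa$ with $0<\kappa\le1$. There are $\exp(y^{1+o(1)})$ of them up to $x$, so one expects $g(x,y)$ to decay exponentially in a power of $y$. The bounds that we know of in the literature are far weaker. The saddle-point method of Hildebrand and Tenenbaum \cite{HT86} gives
$$g(x,y)\ll\exp\big(-(\log y)^{3/2-\eps}\big).$$
In answer to a question of Erd\H os, Berend and Harmse \cite{BH} proved that consecutive divisors of $n!$ near $\sqrt{n!}$ have ratio at most $1+\exp(-c(\log n)^2)$. This is a result about smooth numbers with $y=n=(\log x)^{1-o(1)}$, and it replaces the exponent $3/2$ by $2$.

There is a limit to what information about zeros supplies here. If $\zeta(s)$ has no zeros with $\Re s>\theta$, then the explicit formula gives access to intervals of relative length about $\exp(-y^{1-\theta})$; see Remark~\ref{rem:RH}. Reaching $\exp(-y^{1/2-o(1)})$ by that route therefore requires the Riemann hypothesis, and it is natural to ask whether the hypothesis can be dispensed with.

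We show that it can. The following theorem is a consequence of the more precise Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:intro}
There are absolute constants $c>0$ and $y_0$ such that, whenever $y_0\le y\le\log x$,
$$g(x,y)\le\exp\left(-\frac{c\sqrt y}{(\log y)^3}\right).$$
\end{theorem}

Counting shows that, for $y=(\log x)^\kappa$, the exponent $1/2$ cannot be replaced by any number greater than $1$ (Remark~\ref{rem:count}). We expect the true exponent to be $1$, but we do not prove this.

Our second result concerns the problem of Berend and Harmse. The exponent is smaller because the multiplicity of each prime is now restricted.

\begin{theorem}\label{thm:fact}
There is an absolute constant $c>0$ such that, for all large $n$ and all real $x$ with $e^n\le x\le e^{-n}n!$, some divisor $D$ of $n!$ satisfies
$$x\le D\le x+x\exp\left(-\frac{c\,n^{2/5}}{(\log n)^3}\right).$$
\end{theorem}

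Neither proof uses the zeta function. After taking logarithms, we have to show that sums of the numbers $\log2,\ldots,\log y$ leave no large gaps. The basic obstruction would be a real number $t$ for which all the $t\log m$ are very close to integers. We exclude this by an argument modelled on Pisot's treatment of the sequences $\lambda\alpha^m$ (see \cite{Pisot} and \cite[Chapter VIII]{Cassels}): the pigeonhole principle produces a linear relation among the nearest integers, and induction propagates it. We then look for a lattice point in a thin slice of a simplex, much as in Kannan's approach to the Frobenius problem \cite{Kannan}, and find one by a theorem of Reis and Rothvoss \cite{RR}.

Section~\ref{sec:basics} collects the results that we quote. Section~\ref{sec:logs} contains the key estimate, Proposition~\ref{prop:key}. We prove Theorem~\ref{thm:intro} in Section~\ref{sec:main} and Theorem~\ref{thm:fact} in Section~\ref{sec:fact}, and we end with some examples in Section~\ref{sec:exam}.

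\section{Basics}\label{sec:basics}

All logarithms are natural. We write $\|u\|$ for the distance from the real number $u$ to the nearest integer, and $|v|$ for the Euclidean length of a vector $v$. A \emph{convex body} is a compact convex set with nonempty interior. For sets $K,K'\subseteq\R^\ell$ we put $K\pm K'=\{v\pm v':v\in K,\ v'\in K'\}$.

We need three classical inequalities, due respectively to Hoeffding, A.~A.~Markov, and Hadamard.

\begin{lemma}\label{lem:classical}
\leavevmode
\begin{itemize}
\item[(a)] Let $\xi_0,\ldots,\xi_N$ be independent uniform random signs, and let $a_0,\ldots,a_N$ be real numbers with $\sum a_i^2\le V$, where $V>0$. For $s>0$, the probability that $|\sum\xi_ia_i|>s$ is at most $2\exp(-s^2/(2V))$.
\item[(b)] If $P$ is a real polynomial of degree at most $k$ and $I$ is a closed interval of length $m$, then $\max_I|P'|\le(2k^2/m)\max_I|P|$.
\item[(c)] Let $f$ be bounded and analytic on the strip $\sigma_0\le\Re w\le\sigma_1$, with $|f|\le M_j$ on the line $\Re w=\sigma_j$. If $0\le\theta\le1$, then $|f|\le M_0^{1-\theta}M_1^\theta$ on the line $\Re w=(1-\theta)\sigma_0+\theta\sigma_1$.
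\end{itemize}
\end{lemma}

We turn to the geometry of numbers. For a real $d\times\ell$ matrix $V$ of rank $d$, put
$$\Delta(V)=\sqrt{\det(VV^{T})}.$$
This is the determinant of the lattice generated by the rows of $V$, and it is also the length of the exterior product of those rows.

\begin{lemma}\label{lem:geom}
Let $V$ be a real $d\times\ell$ matrix of rank $d$.
\begin{itemize}
\item[(a)] Some nonzero integer combination of the rows of $V$ has length at most $\sqrt d\,\Delta(V)^{1/d}$.
\item[(b)] If $K\subseteq\R^\ell$ is a convex body, then $\vol_d(V(K-K))\le4^d\vol_d(VK)$.
\item[(c)] If $K\subseteq\R^\ell$ is a ball of radius $R$, then $\vol_d(VK)\ge(2R/\sqrt d)^d\Delta(V)$.
\item[(d)] If $K=[-B,B]^\ell$, then $\vol_d(VK)\ge(2B)^d\Delta(V)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is Minkowski's theorem, and (b) is the Rogers--Shephard inequality \cite{RS} applied to $VK$. In (c), the volume is $\Delta(V)$ times that of a $d$-dimensional ball of radius $R$, and this ball contains a cube of side $2R/\sqrt d$. In (d), the volume is $(2B)^d$ times the sum of the absolute values of the $d\times d$ minors of $V$ \cite{Shephard}. By the Cauchy--Binet formula, the squares of these minors add up to $\Delta(V)^2$.
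\end{proof}

The \emph{covering radius} $\mu(K)$ of a convex body $K\subseteq\R^\ell$ is the least $\mu>0$ such that $\mu K+\Z^\ell=\R^\ell$. The next theorem, of Reis and Rothvoss \cite{RR}, sharpens a bound of Kannan and Lov\'asz \cite{KL}. Its proof rests on the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RSD}.

\begin{theorem}\label{thm:RR}
There is an absolute constant $C_0\ge1$ such that, for every $\ell\ge2$ and every convex body $K\subseteq\R^\ell$, not necessarily symmetric,
$$\mu(K)\le C_0(\log\ell)^3\,\max_W\left(\frac{\det\Pi_W(\Z^\ell)}{\vol_{\dim W}\Pi_W(K)}\right)^{1/\dim W}.$$
Here $W$ runs over the nonzero subspaces spanned by integer vectors, and $\Pi_W$ is the orthogonal projection onto $W$.
\end{theorem}

\begin{corollary}\label{cor:RR}
Let $\ell\ge2$ and let $K\subseteq\R^\ell$ be a convex body. Suppose that
$$\vol_d(UK)^{1/d}\ge C_0(\log\ell)^3$$
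for all $1\le d\le\ell$ and all integer $d\times\ell$ matrices $U$ of rank $d$. Then $K$ contains a point of $\Z^\ell$.
\end{corollary}

\begin{proof}
Given $W$ of dimension $d$, let the rows of $U$ be a basis of $W\cap\Z^\ell$. This lattice is dual to $\Pi_W(\Z^\ell)$, so $\det\Pi_W(\Z^\ell)=1/\Delta(U)$. Moreover, $\vol_d(UK)=\Delta(U)\vol_d\Pi_W(K)$. Theorem~\ref{thm:RR} now gives $\mu(K)\le1$, and hence $0\in K+\Z^\ell$.
\end{proof}

\section{Sums of logarithms}\label{sec:logs}

In this section we show that the numbers $t\log m$, for $m\le y$, cannot all be very close to integers. We use two properties of signed sums of logarithms. The first is that such a sum cannot be extremely small on a half-line that starts near its singularities. Both the statement and the proof are analogues of the lower bounds of Borwein, Erd\'elyi, and K\'os \cite{BEK} for polynomials with bounded coefficients.

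\begin{lemma}\label{lem:lower}
Let $N\ge1$, and let $\eps_0,\ldots,\eps_N\in\{-1,0,1\}$ satisfy $\eps_0\ne0$ and $\sum\eps_i=0$. Put $F(z)=\sum_{i=0}^N\eps_i\log(z+i)$. Then for every real $M\ge1$ we have
$$\sup_{u\ge M}|F(u)|\ge(320N^2)^{-2\pi\sqrt M}.$$
\end{lemma}

\begin{proof}
We first find a point where $F$ is not small. We have
$$F(\tfrac14)-2F(\tfrac12)+F(\tfrac34)=-\sum_{i=0}^N\eps_i\log\left(1+\frac1{(4i+1)(4i+3)}\right).$$
The term $i=0$ has absolute value $\log(4/3)$, and the other terms contribute at most $\sum_{i\ge1}1/(16i(i+1))=1/16$. Since $\log(4/3)-1/16>1/5$, there is $u_0\in\{1/4,1/2,3/4\}$ with $|F(u_0)|\ge1/20$.

With the principal branch of the logarithm, $F$ is analytic off the ray $(-\infty,0]$. If $z$ is at distance at least $1/16$ from this ray, then $|z+s|\ge1/16$ for all $s\ge0$. As $\sum\eps_i=0$, it follows that
\begin{equation}\label{eq:bounded}
|F(z)|=\left|\sum_{i=0}^N\eps_i\int_0^i\frac{ds}{z+s}\right|\le16N^2.
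\end{equation}

Define $\sigma_0<\sigma_*$ in $(0,\pi/2)$ by $M\sin^2\sigma_0=1/16$ and $M\sin^2\sigma_*=u_0$. Let $w$ have real part $\sigma\in[\sigma_0,\pi/2]$, and put $z=M\sin^2w$. Then
$$|z-M|-|z|=M\big(|\cos w|^2-|\sin w|^2\big)=M-2M\sin^2\sigma\le M-\tfrac18.$$
The function $z\mapsto|z-M|-|z|$ is $2$-Lipschitz and equals $M$ on the ray $(-\infty,0]$. Hence $z$ is at distance at least $1/16$ from the ray. By \eqref{eq:bounded}, the function $f(w)=F(M\sin^2w)$ is analytic and bounded by $16N^2$ on the strip $\sigma_0\le\Re w\le\pi/2$.

The line $\Re w=\pi/2$ is mapped onto $[M,\infty)$, so on this line $|f|\le S$, where $S$ is the supremum in the statement. Lemma~\ref{lem:classical}(c) gives
$$\frac1{20}\le|f(\sigma_*)|\le16N^2S^\theta,$$
where
$$\theta=\frac{\sigma_*-\sigma_0}{\pi/2-\sigma_0}\ge\frac2\pi(\sin\sigma_*-\sin\sigma_0)\ge\frac1{2\pi\sqrt M}.$$
Thus $S\ge(320N^2)^{-1/\theta}\ge(320N^2)^{-2\pi\sqrt M}$.
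\end{proof}

The second property is that, far enough from its singularities, such a sum cannot jump from a neighbourhood of $0$ to a neighbourhood of another integer. The use of Markov's inequality below is the familiar way of comparing a polynomial on a grid and on an interval; cf.\ \cite{EZ}.

\begin{lemma}\label{lem:jump}
Let $k,N\ge1$ be integers and let $t>0$ satisfy $t(N+1)3^{-k}\le1/20$. Let
$$G(u)=t\sum_{i=0}^N\eps_i\log(u+b_i),$$
where $-1\le\eps_i\le1$ and $b_i\ge0$. Suppose that $\|G(m)\|\le1/20$ for all integers $m\ge4k^2$, and that $|G(m)|\le1/20$ for all sufficiently large integers $m$. Then $|G(u)|\le1/4$ for all real $u\ge4k^2$.
\end{lemma}

\begin{proof}
Let $m\ge4k^2$ be an integer such that $|G(j)|\le1/20$ for every integer $j>m$. We show that $|G|\le1/4$ on $I=[m,2m]$. This implies that $|G(m)|=\|G(m)\|\le1/20$, so the lemma follows by downward induction on $m$.

Let $P$ be the Taylor polynomial of $G$ of degree $k$ at $3m/2$. For $u\in I$ we have $\log(u+b_i)=\log(3m/2+b_i)+\log(1+s_i)$ with $|s_i|\le1/3$. Therefore
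$$\max_I|G-P|\le t(N+1)3^{-k}\le\tfrac1{20}.$$
In particular, $|P(j)|\le1/10$ for $j=m+1,\ldots,2m$. Every point of $I$ is within distance $1$ of such a $j$, so Lemma~\ref{lem:classical}(b) gives
$$\max_I|P|\le\frac1{10}+\frac{2k^2}m\max_I|P|\le\frac1{10}+\frac12\max_I|P|.$$
Hence $\max_I|P|\le1/5$, and $\max_I|G|\le1/4$.
\end{proof}

For the rest of the paper we put $c_1=10^{-4}$.

\begin{proposition}\label{prop:key}
Let $y$ be a sufficiently large integer, and let $t$ be a real number with
$$\frac1{2\log y}\le|t|\le\exp\left(\frac{c_1\sqrt y}{\log y}\right).$$
Then
$$\sum_{m=2}^y\|t\log m\|^2\ge\frac{c_1}{\log y}.$$
\end{proposition}

\begin{proof}
We may assume that $t>0$. If $t\le1/4$, then the sequence $t\log m$, $1\le m\le y$, climbs from $0$ to at least $1/2$ in steps smaller than $1/4$. If $1/4\le t\le\sqrt y$, then in the range $4\sqrt y\le m\le y$ it climbs by more than $1$ in steps of at most $1/4$. In both cases some $m$ has $\|t\log m\|\ge1/4$, and we are done.

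Now let $t\ge\sqrt y$, and put
$$k=\lceil6\log t\rceil,\qquad N=2k^2,\qquad J=\lceil200\log y\rceil^2.$$
Then $2^k\ge t^4$ and $k\le7\log t$. The upper bound on $t$ gives
\begin{equation}\label{eq:room}
4JN\le8\,(201\cdot7c_1)^2y\le y\le t^2.
\end{equation}
In particular,
\begin{equation}\label{eq:tail}
t(N+1)2^{-k}\le1/t.
\end{equation}
For $1\le m\le y$, let $v(m)$ be $t\log m$ minus a nearest integer, and put $v(m)=0$ for all other integers $m$. Suppose, for a contradiction, that $\sum_m v(m)^2<c_1/\log y$.

\medskip
\emph{Step 1: choosing the coefficients.}
Call a vector $\xi=(\xi_0,\ldots,\xi_N)\in\{-1,1\}^{N+1}$ \emph{good} if
$$\left|\sum_{i=0}^N\xi_i\,v(m+Ji)\right|\le\frac1{20}\qquad\text{for all }m\in\Z.$$
By Lemma~\ref{lem:classical}(a), a random $\xi$ violates this inequality at a given $m$ with probability at most $2y^{-12}$. Only the integers $m$ with $1-JN\le m\le y$ matter, and there are at most $2y$ of them. So at least $2^N$ vectors are good.

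Associate with each good $\xi$ the $k+1$ numbers $\sum_i\xi_i(i/N)^j$, $0\le j\le k$, where $0^0=1$. They lie in $[-N-1,N+1]$. By \eqref{eq:room}, this interval can be covered by at most $t^4\le2^k$ intervals of length $t^{-2}$. Since $2^{k(k+1)}<2^N$, there are distinct good vectors $\xi,\xi'$ whose associated numbers differ by at most $t^{-2}$ for each $j$. The vector $\eps=(\xi-\xi')/2\in\{-1,0,1\}^{N+1}$ is nonzero and satisfies
\begin{align}
\left|\sum_{i=0}^N\eps_i(i/N)^j\right|&\le t^{-2}&&(0\le j\le k),\label{eq:moments}\\
\left|\sum_{i=0}^N\eps_i\,v(m+Ji)\right|&\le\frac1{20}&&(m\in\Z).\label{eq:errors}
\end{align}
The case $j=0$ of \eqref{eq:moments} shows that $\sum\eps_i=0$.

\medskip
\emph{Step 2: propagation.}
Let $h$ be the least index with $\eps_h\ne0$, and define
$$G(u)=t\sum_{i=h}^N\eps_i\log\big(u+J(i-h)\big)\qquad(u>0).$$
If $u\ge3JN$, then $u'=u-Jh\ge2JN$, and
$$G(u)=t\sum_{i=0}^N\eps_i\log\left(1+\frac{Ji}{u'}\right)
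=t\sum_{j\ge1}\frac{(-1)^{j-1}}j\left(\frac{JN}{u'}\right)^j\sum_{i=0}^N\eps_i(i/N)^j.$$
We use \eqref{eq:moments} for $j\le k$ and the trivial bound $N+1$ for $j>k$. With \eqref{eq:tail}, this gives
$$|G(u)|\le\frac1t+t(N+1)2^{-k}\le\frac2t\le\frac1{20}\qquad(u\ge3JN).$$
If instead $m$ is an integer with $1\le m\le3JN$, then by \eqref{eq:room} the integers $m+J(i-h)$, $h\le i\le N$, all lie in $[1,y]$. Thus $G(m)$ differs by an integer from $\sum_i\eps_iv(m-Jh+Ji)$, and \eqref{eq:errors} gives $\|G(m)\|\le1/20$. In view of \eqref{eq:tail}, Lemma~\ref{lem:jump} applies, and so $|G(u)|\le1/4$ for all real $u\ge4k^2$.

\medskip
\emph{Step 3: the contradiction.}
Since $\sum\eps_i=0$, we have
$$F(z):=\sum_{i=h}^N\eps_i\log(z+i-h)=\frac{G(Jz)}t\qquad(z>0).$$
Hence $|F|\le1/t$ on $[M,\infty)$, where $M=\max(1,4k^2/J)$. After reindexing the coefficients and padding them with zeros, we obtain from Lemma~\ref{lem:lower} that
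$$\log t\le2\pi\sqrt M\,\log(320N^2).$$
If $M=1$, this says that $\log t=O(\log\log t)$, which is false because $t\ge\sqrt y$ and $y$ is large. Otherwise
$$\sqrt M=\frac{2k}{\sqrt J}\le\frac{14\log t}{200\log y}.$$
Also $320N^2\le y^2$ by \eqref{eq:room}. We conclude that $\log t\le(56\pi/200)\log t$, which is again false.
\end{proof}

\section{The first main result}\label{sec:main}

We now prove the following stronger form of Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_1\ge1$ such that, if $y$ is a sufficiently large integer and $\log x\ge C_1y(\log y)^4$, then
$$g(x,y)\le\exp\left(-\frac{10^{-5}\sqrt y}{\log y}\right).$$
\end{theorem}

To deduce Theorem~\ref{thm:intro}, let $y\le\log x$ be large and put $y'=\lfloor y/(C_1(\log y)^4)\rfloor$. Then $C_1y'(\log y')^4\le\log x$, so Theorem~\ref{thm:main} applies to $y'$. It remains to note that $g(x,y)\le g(x,y')$ and $\sqrt{y'}/\log y'\gg\sqrt y/(\log y)^3$.

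\begin{remark}\label{rem:count}
For large $x$, the number of $y$-smooth integers in $[x,2x]$ is at most $H=(2\log x)^{\pi(y)}$. They cut this interval into at most $H+1$ pieces, and the midpoint $x'$ of a longest piece satisfies $g(x',y)\ge1/(4H+4)$. For $y=(\log x)^\kappa$ with $\kappa>0$ fixed, this gives $g(x',y)\ge\exp(-O_\kappa(y))$. In the same way, $n!$ has at most $(n+1)^{\pi(n)}=e^{O(n)}$ divisors, so the exponent $2/5$ in Theorem~\ref{thm:fact} cannot be replaced by a number greater than $1$.
\end{remark}

\begin{remark}\label{rem:RH}
This remark is only for comparison and is not used in the proofs. To treat intervals of relative length $1/T$, the classical method needs cancellation in $\sum_{p\le y}p^{-it}$ for $|t|$ up to about $T$. If $\zeta(s)\ne0$ for $\Re s>\theta$, then the explicit formula gives
$$\sum_{m\le y}\Lambda(m)\Big(1-\frac my\Big)m^{-it}=\frac{y^{1-it}}{(1-it)(2-it)}+O\big(y^\theta\log(|t|+2)\big).$$
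This is nontrivial only when $\log|t|\ll y^{1-\theta}$. For every fixed $\theta>1/2$ that range is smaller than the one in Proposition~\ref{prop:key}. For $\theta=1/2$ the two bounds on $\log|t|$ differ by a factor of order $\log y$.
\end{remark}

Proposition~\ref{prop:key} gives very little cancellation, and we make up for this with the geometry of numbers. We need some notation and two auxiliary results. Let $y$ be a large integer, put $\ell=y-1$, and index the coordinates of $\R^\ell$ by $m=2,\ldots,y$. Put
$$\omega=(\log2,\log3,\ldots,\log y),\qquad T=\exp\left(\frac{c_1\sqrt y}{\log y}\right).$$
Let $A$ be the symmetric $\ell\times\ell$ matrix that fixes every vector orthogonal to $\omega$ and sends $\omega$ to $\omega/T$. Thus
\begin{equation}\label{eq:A}
Az=z-\Big(1-\frac1T\Big)\frac{\omega\cdot z}{|\omega|^2}\,\omega,\qquad\omega\cdot Az=\frac{\omega\cdot z}T.
\end{equation}

\begin{lemma}\label{lem:det}
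Let $U$ be an integer $d\times\ell$ matrix of rank $d$. Then
$$\Delta(UA)^{1/d}\ge\sqrt{\frac{c_1}{d\log y}}.$$
If $d\ge\sqrt y/\log y$, then also $\Delta(UA)^{1/d}\ge1/2$.
\end{lemma}

\begin{proof}
We claim that $|Aa|^2\ge c_1/\log y$ for every nonzero $a\in\Z^\ell$. Write $a=t\omega+v$ with $v$ orthogonal to $\omega$, so that
$$|Aa|^2=|v|^2+t^2|\omega|^2/T^2.$$
If $|t|>T$, the second term exceeds $1$. If $|t|<1/(2\log y)$, choose $m$ with $a_m\ne0$; then $|v|\ge|a_m-t\log m|\ge1/2$. In the remaining case
$$|v|^2=\sum_{m=2}^y(a_m-t\log m)^2\ge\sum_{m=2}^y\|t\log m\|^2\ge\frac{c_1}{\log y}$$
by Proposition~\ref{prop:key}. This proves the claim. Every nonzero integer combination of the rows of $UA$ is the transpose of such a vector $Aa$, so the first inequality follows from Lemma~\ref{lem:geom}(a).

The eigenvalues of $A$ are $1/T,1,\ldots,1$. The $d$-th exterior power of $A$ is therefore symmetric with all eigenvalues at least $1/T$. Hence $\Delta(UA)\ge\Delta(U)/T\ge1/T$, because $\Delta(U)^2$ is a positive integer. If $d\ge\sqrt y/\log y$, then $T^{-1/d}\ge e^{-c_1}\ge1/2$.
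\end{proof}

With $C_0$ as in Theorem~\ref{thm:RR}, we put
\begin{equation}\label{eq:RB}
C_1=200C_0,\qquad R=C_1y^{1/2}(\log y)^3,\qquad B=\big\lceil C_1y^{1/4}(\log y)^3\big\rceil.
\end{equation}

\begin{proposition}\label{prop:point}
Let $K_0\subseteq\R^\ell$ be either the ball of radius $R$ centred at the origin or the cube $[-B,B]^\ell$. Then every convex body $K$ with $K-K\supseteq AK_0$ contains a point of $\Z^\ell$.
\end{proposition}

\begin{proof}
We verify the hypothesis of Corollary~\ref{cor:RR}. Let $U$ be an integer $d\times\ell$ matrix of rank $d$, and put $\rho=\vol_d(UK)^{1/d}$. By Lemma~\ref{lem:geom}(b), we have $\rho\ge\frac14\vol_d(UAK_0)^{1/d}$. Note that $C_1\sqrt{c_1}=2C_0$.

Suppose that $K_0$ is the ball. Lemma~\ref{lem:geom}(c) gives $\rho\ge R\,\Delta(UA)^{1/d}/(2\sqrt d)$. If $d\le\sqrt y/\log y$, then the first part of Lemma~\ref{lem:det} yields
$$\rho\ge\frac{R\sqrt{c_1}}{2d\sqrt{\log y}}\ge C_0(\log y)^{7/2}.$$
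Otherwise the second part yields $\rho\ge R/(4\sqrt y)\ge C_0(\log y)^3$.

Suppose that $K_0$ is the cube. Lemma~\ref{lem:geom}(d) gives $\rho\ge\frac12B\,\Delta(UA)^{1/d}$. The two parts of Lemma~\ref{lem:det} show that $\Delta(UA)^{1/d}\ge\sqrt{c_1}\,y^{-1/4}$ for every $d$. So again $\rho\ge C_0(\log y)^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $L=\log x$ and $\delta=R|\omega|/T$. Since $|\omega|\le\sqrt y\log y$, we have
$$R|\omega|\le C_1y(\log y)^4\le L.$$
Consider the convex body
$$K=\{a\in\R^\ell:\ a_m\ge0\text{ for all }m,\quad L\le\omega\cdot a\le L+\delta\}.$$
We claim that $K-K\supseteq AK_0$, where $K_0$ is the ball of radius $R$ centred at the origin.

Let $z\in AK_0$. By \eqref{eq:A}, we have $|z|\le R$ and $|\omega\cdot z|\le\delta$. As $K-K$ is symmetric, we may assume that $\omega\cdot z\ge0$. Write $z=z^+-z^-$, where $z^+$ and $z^-$ are the coordinatewise positive and negative parts. Then $\omega\cdot z^-\le R|\omega|\le L$, so there is a vector $w$ with nonnegative coordinates such that $\omega\cdot(z^-+w)=L$. It follows that $\omega\cdot(z^++w)=L+\omega\cdot z\in[L,L+\delta]$. Both $z^++w$ and $z^-+w$ thus lie in $K$, and their difference is $z$. This proves the claim.

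By Proposition~\ref{prop:point}, there is an integer vector $a\in K$. The number $\prod_{m=2}^ym^{a_m}$ is then a $y$-smooth integer in $[x,xe^\delta]$. Hence, for large $y$,
$$g(x,y)\le e^\delta-1\le\frac{2C_1y(\log y)^4}T\le T^{-1/10},$$
which is the required bound.
\end{proof}

\section{Divisors of factorials}\label{sec:fact}

For divisors we need upper bounds on the individual exponents, so we use the cube in place of the ball. A large divisor of $n!$ gives a first approximation to $x$, and a lattice point supplies the correction.

\begin{proof}[Proof of Theorem~\ref{thm:fact}]
Let $y=\lfloor n^{4/5}/(\log n)^4\rfloor$, and keep the notation of Section~\ref{sec:main}. Put
$$P=y!,\qquad Q=P^{7B},\qquad\delta=\frac{B\log P}T.$$
By \eqref{eq:RB}, we have $By\log y=O(n/\log n)$. For large $n$ it follows that
$$7By\le n,\qquad Q\le e^{n/2},\qquad\delta\le n/T\le1/4.$$
Also $P^B\ge n$. Since $(y!)^{7B}$ divides $(7By)!$, the number $Q$ divides $n!$.

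Let $x'=xe^\delta$. Our hypothesis on $x$ gives $1\le x'/P^{3B}\le n!/Q$. Let $D_1$ be the largest divisor of $n!/Q$ that does not exceed $x'/P^{3B}$. All prime factors of $n!/Q$ are at most $n$, so by maximality $nD_1\ge x'/P^{3B}$. Consequently
$$x'/D_1=P^s\qquad\text{for some real }s\in[3B,4B].$$

Let $K_0=[-B,B]^\ell$ and $K=(s,\ldots,s)+AK_0$. For $z\in K_0$ we have $|\omega\cdot z|\le B\log P$. Since $\log P\sim y\log y$ and $|\omega|^2\sim y(\log y)^2$, formula \eqref{eq:A} shows that every coordinate of $Az$ has absolute value at most
$$B+\frac{B\log P\,\log y}{|\omega|^2}\le3B,$$
and that $|\omega\cdot Az|\le\delta$. Thus $K\subseteq[0,7B]^\ell$, and every $a\in K$ satisfies $|\omega\cdot a-s\log P|\le\delta$.

We have $K-K=2AK_0\supseteq AK_0$, so Proposition~\ref{prop:point} provides an integer vector $a\in K$. The integer $D_2=\prod_{m=2}^ym^{a_m}$ divides $Q$, and hence $D=D_1D_2$ divides $n!$. Moreover, $|\log D-\log x'|\le\delta$, so
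$$x\le D\le xe^{2\delta}\le x\left(1+\frac{4n}T\right).$$
Since $\log T\gg n^{2/5}/(\log n)^3$, the theorem follows.
\end{proof}

\section{Examples}\label{sec:exam}

We close with four special cases and consequences of our theorems.

\begin{example}
Fix $0<\kappa\le1$, let $y=(\log x)^\kappa$, and define $\beta=\beta(x)$ by
$$\sup_{x\le x'\le2x}g(x',y)=\exp\big(-(\log x)^\beta\big).$$
Theorem~\ref{thm:intro} and Remark~\ref{rem:count} show that
$$\kappa/2-o(1)\le\beta\le\kappa+o(1).$$
The bounds of \cite{BH,HT86,Tijdeman} do not keep $\beta$ away from $0$.
\end{example}

\begin{example}
Suppose that we want to approximate real numbers by smooth integers with relative error at most $1/Z$, where $Z$ is large. Theorem~\ref{thm:main} shows that, for a suitable absolute constant $C$, primes of size at most $C(\log Z\,\log\log Z)^2$ suffice for every
$$x\ge\exp\big(C(\log Z)^2(\log\log Z)^6\big).$$
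Thus the primes, and the number of digits from which the approximation is possible, are both bounded by a polynomial in the number of digits of accuracy.
\end{example}

\begin{example}
Apply Theorem~\ref{thm:fact} with $x=\sqrt{n!}$. For every large $n$ we obtain a factorization $n!=DD'$ with
$$1\le D/D'\le1+\exp\big(-n^{2/5-o(1)}\big).$$
\end{example}

\begin{example}
Fix $\kappa>1$, let $y=(\log x)^\kappa$, and let
$$I=\left[x,\ x+x\exp\left(-\frac{\sqrt{\log x}}{(\log\log x)^4}\right)\right].$$
Then $I$ contains $x^{1-1/\kappa+o(1)}$ integers that are $y$-smooth. To see this, recall that the number of $(\log X)^\kappa$-smooth integers up to $X$ is $X^{1-1/\kappa+o(1)}$ \cite{Granville}. This gives the upper bound. It also gives at least $x^{1-1/\kappa-o(1)}$ integers $b\le x^{1-1/\log\log x}$ that are $y$-smooth. For each such $b$, apply Theorem~\ref{thm:intro} to $x/b$ with smoothness bound $\log x/\log\log x$. We obtain a $y$-smooth multiple of $b$ in $I$. By the divisor bound, each integer in $I$ arises from at most $x^{o(1)}$ values of $b$, and the lower bound follows.
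\end{example}

\end{document}
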